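\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts,enumerate}
\allowdisplaybreaks
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\mR}{\mathcal R}
\newcommand{\mS}{\mathcal S}
\newcommand{\mV}{\mathcal V}
\newcommand{\mK}{\mathcal K}
\newcommand{\mD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We study the wave operators of $H=(-\Delta)^m+V$ on $\R^n$, $n>2m$, when zero energy is regular. We prove that their low energy part is bounded on $L^p$ for all $1\le p\le\infty$ if $|V(x)|\les\la x\ra^{-\beta}$ with $\beta>\max(2m,\frac{n+1}2)$, and that this fails when $\beta=\max(2m,\frac{n+1}2)$. Under the same decay we determine exactly how much H\"older smoothness the full wave operators require. We also treat large potentials in a scaling-critical class, which for $-\Delta+V$ on $\R^3$ contains the space $\dot B^{1/2}$ of Beceanu and Schlag.
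\end{abstract}

\title[Optimal conditions for $L^p$-continuity of wave operators]{Optimal decay and smoothness for the $L^p$-continuity of wave operators for classical and higher order Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $m\in\mathbb N$ and $n>2m$. Let $H_0=(-\Delta)^m$ and $H=H_0+V$ on $\R^n$, with $V$ real-valued. This paper asks which potentials make the wave operators
$$
W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}
$$
bounded on $L^p(\R^n)$ for every $1\le p\le\infty$. If $|V(x)|\les\la x\ra^{-\beta}$ with $\beta>1$, they exist and are complete, \cite{Agm}. The identity $f(H)P_{ac}(H)=W_\pm f(H_0)W_\pm^*$ then turns $L^p$ bounds for $W_\pm$ into estimates for functions of $H$.

Complex conjugation exchanges $W_+$ and $W_-$, so we work with $W:=W_-$. Let $\mR_0^\pm(E)$ and $\mR_V^\pm(E)$ be the boundary values of the resolvents of $H_0$ and $H$ at $E\pm i0$. Then
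\begin{equation}\label{stat}
W=I-\frac1{2\pi i}\int_0^\infty\mR_V^+(E)V[\mR_0^+(E)-\mR_0^-(E)]\,dE.
\end{equation}
For $\chi\in C_c^\infty(\R)$ and $k\ge0$, the low energy tail of the Born series is
$$
W_{low,k}=\frac1{2\pi i}\int_0^\infty\chi(E)(\mR_0^+V)^k\mR_V^+(V\mR_0^+)^kV[\mR_0^+-\mR_0^-]\,dE .
$$
In particular $W_{low,0}=\chi(H_0)-W\chi(H_0)$. We call zero energy \emph{regular} if $Hu=0$ has no nonzero solution in $L^{2n/(n-2m)}$. This is equivalent to the invertibility of the Birman--Schwinger operator $M^+(0)$ used in \cite{EG2}.

Erdo\u{g}an and Green \cite{EG2} proved that $W_{low,k}$ is bounded on every $L^p$ if $\beta>n+4$ ($n$ odd) or $\beta>n+3$ ($n$ even). They assume that zero is regular, that there are no positive eigenvalues, that $\chi$ is supported near zero, and that $k$ is large. We find the exact decay threshold. Put
$$
\beta_*=\max\Big(2m,\frac{n+1}2\Big),\qquad \alpha=\frac{n+1}2-2m .
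$$

\begin{theorem}\label{thm:low}
Let $n>2m\ge2$ and $|V(x)|\les\la x\ra^{-\beta}$ for some $\beta>\beta_*$. Let $\chi\in C_c^\infty(\R)$. Assume that zero energy is regular and that $H$ has no positive eigenvalue in $\supp\chi$. Then $W_\pm\chi(H_0)$, and $W_{low,k}$ for every $k\ge0$, are bounded on $L^p(\R^n)$ for all $1\le p\le\infty$.
\end{theorem}

High energies need no further decay. Below, $C^s$ is the space of functions with $s$ bounded continuous derivatives if $s$ is an integer, and the H\"older space otherwise.

\begin{theorem}\label{thm:full}
Let $n>2m\ge2$ and $|V(x)|\les\la x\ra^{-\beta}$ for some $\beta>\beta_*$. If $n\ge4m$, assume also that $\la x\ra^\beta V\in C^s$, where $s=\alpha$ when $n$ is odd and $s>\alpha$ when $n$ is even. If zero energy is regular and $H$ has no positive eigenvalues, then $W_\pm$ are bounded on $L^p(\R^n)$ for all $1\le p\le\infty$.
\end{theorem}

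Neither $\beta$ nor $s$ can be lowered, even to the endpoint.

\begin{theorem}\label{thm:sharp}
Let $n>2m\ge2$. In each of the following cases there is a real potential $V$ with the stated properties for which zero energy is regular and $H$ has no eigenvalues.
\begin{enumerate}[i)]
\item Given an integer $s\ge0$: $\la x\ra^{\beta_*}V\in C^s$, and $W_\pm\chi(H_0)$ is unbounded on $L^\infty$ for every $\chi\in C_c^\infty(\R)$ equal to one near zero.
\item Given $n\ge4m$ and $0\le s\le\alpha$, with $s<\alpha$ if $n$ is odd: $V\in C^s$ has compact support, and $W_\pm$ is unbounded on $L^\infty$.
\end{enumerate}
\end{theorem}

For $s<\alpha$, unboundedness as in ii) is due to Goldberg and Visan \cite{GV} when $m=1$, and to Erdo\u{g}an, Goldberg and Green \cite{EGG} in general. The new case of ii) is $s=\alpha$.

The $L^p$ theory began with Yajima \cite{Yaj1}. For $m=1$ and general $n\ge3$, the results of \cite{Yaj2,FY} require $\beta>n+2$ and $\mathcal F(\la x\ra^{2\sigma}V)\in L^{(n-1)/(n-2)}$ for some $\sigma>\frac{n-2}{n-1}$. For $n=3$, the theorem of Beceanu and Schlag \cite{BS} covers $\beta>\frac52$, whereas $\beta_*=2$. For $m>1$, the best result we know is in \cite{EGG2}, which builds on \cite{EG1,EG2} and includes fractional orders. It requires $\beta>n+4$ ($n$ odd) or $\beta>n+3$ ($n$ even), and more than $\alpha$ derivatives when $n\ge4m-1$. It was suggested in \cite{EGG} that this smoothness is not sharp and that none is needed when $n=4m-1$. Theorem~\ref{thm:full} confirms both points. The recent papers \cite{EGL,CSWY,CMY} concern threshold obstructions, which we do not treat.

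Our method also works in a class invariant under the scaling $V\mapsto\lambda^{2m}V(\lambda\,\cdot)$. Call an exponent $a$ \emph{allowed} if
$$
\max(\alpha,0)\le a<\tfrac{n-1}2,\qquad\text{and } a>\alpha\text{ when }m>1 .
$$
Let $\mV_a$ consist of the sums $V=\sum_jV_j$, where $V_j\in H^a$ is supported in a ball of radius $r_j$ and
$$
\sum_jr_j^{2m+a-\frac n2}\|V_j\|_{\dot H^a}<\infty .
$$
The norm is the infimum of this quantity over all such decompositions. By Sobolev embedding and H\"older's inequality,
\begin{equation}\label{kato}
\|V\|_{L^{n/2m}}+\sup_x\int|x-y|^{2m-n}|V(y)|\,dy\les\|V\|_{\mV_a}.
\end{equation}
Thus $H$ is defined as a form sum. Truncating the sum and mollifying shows that $C_c^\infty$ is dense in $\mV_a$.

\begin{theorem}\label{thm:crit}
Let $n>2m\ge2$, let $a$ be allowed, and let $V\in\mV_a$ be real-valued. If zero energy is regular and $H$ has no positive eigenvalues, then $W_\pm$ exist and are bounded on $L^p(\R^n)$ for all $1\le p\le\infty$.
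\end{theorem}

This covers, in every dimension, potentials with $|\partial^\kappa V|\les\la x\ra^{-2m-\eps-|\kappa|}$. For $m=1$, $n=3$ and $a=0$ it covers the space $\dot B^{1/2}$ defined by $\sum_{j\in\mathbb Z}2^{j/2}\|V\|_{L^2(|x|\approx2^j)}<\infty$. A theorem for that space was stated by Beceanu \cite{Bec}, but the corrected version in \cite{BS} needs more than half a power of additional decay. The paper \cite{BS2} treats small potentials in a stronger scaling-invariant norm and leaves $\dot B^{1/2}$ open. We obtain the $L^p$ bounds in $\dot B^{1/2}$, though not the single-reflection structure formula of \cite{BS}. We do not know whether Theorem~\ref{thm:crit} holds with $a=\alpha\geq0$ when $m>1$.

Combining Theorem~\ref{thm:full} with the free dispersive estimates (see \cite{EGG} for the second) gives the following.

\begin{corollary}
Under the hypotheses of Theorem~\ref{thm:full},
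$$
\|e^{-itH}P_{ac}(H)\|_{1\to\infty}\les|t|^{-\frac n{2m}},\qquad
\|H^{\frac{n(m-1)}{2m}}e^{-itH}P_{ac}(H)\|_{1\to\infty}\les|t|^{-\frac n2}.
$$
\end{corollary}

For $m=1$ and all odd $n$ this reaches the regularity $C^{(n-3)/2}$ shown to be necessary in \cite{GV}. For $n=5,7$ that regularity was reached in \cite{EG0}.

The proof starts from Yajima's formula \cite{Yaj1}, extended to $m>1$ in \cite{EG1}. It writes the first Born term as a superposition of Euclidean isometries, each followed by a half-space cut-off. Our main observation is that the formula can be iterated without loss. The isometries commute with $H_0$, and the cut-off can be absorbed into the next factor of $V$, because only derivatives parallel to its boundary are needed. The use of such superpositions together with a Wiener lemma to handle large potentials goes back to \cite{Bec,BS}; see also \cite{BG}.

In Section~\ref{sec:res} we set up the function spaces and reduce Theorems~\ref{thm:low}, \ref{thm:full} and \ref{thm:crit} to four propositions. These are proved in Sections~\ref{sec:born}--\ref{sec:end}. Section~\ref{sec:counter} proves Theorem~\ref{thm:sharp}, and Section~\ref{sec:tech} proves two technical lemmas.

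\section{Resolvent Expansions}\label{sec:res}

We write $D=-i\nabla$, $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$ and $e_\xi(x)=e^{ix\cdot\xi}$. The space $L_c^\infty$ consists of the bounded functions with compact support. Fix a smooth radial cut-off $\chi_0$, equal to one on $|\xi|\le1$ and supported in $|\xi|<2$. Let $\psi=\chi_0-\chi_0(2\,\cdot)$, and let $P_\mu=\psi(D/\mu)$ for dyadic $\mu$. Let $\widetilde\psi$ be smooth and radial, supported in $\frac14<|\xi|<4$, and equal to one on $\supp\psi$.

Put $R(\lambda)=\mR_0^+(\lambda^{2m})$. By the splitting identity and the expansions of Hankel functions (see \cite{EG1,EG2,EGG}), its kernel is $|x-y|^{2m-n}\Phi(\lambda|x-y|)$. Here $\Phi$ is smooth on $(0,\infty)$, $\Phi(0)>0$, and for some $c\neq0$
\begin{equation}\label{kernel}
|t^k\partial_t^k(\Phi(t)-\Phi(0))|\les_k t\quad(t\les1),\qquad
\Phi(t)=ct^\alpha e^{it}(1+O(t^{-1}))\quad(t\gtrsim1).
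\end{equation}
Let $j(t)$ be the mean of $e^{it\omega_1}$ over $\omega\in S^{n-1}$. Then
\begin{equation}\label{bessel}
j(t)=e^{it}a_+(t)+e^{-it}a_-(t),\qquad|a_\pm^{(k)}(t)|\les_k\la t\ra^{-\frac{n-1}2-k},
\end{equation}
and $a_\pm(t)=c_\pm t^{-\frac{n-1}2}(1+O(t^{-1}))$ as $t\to\infty$, with $c_\pm\ne0$.

With $p_0=\frac{2n}{n+2m}$ we have the uniform Sobolev estimate
\begin{equation}\label{krs}
\|(H_0-z)^{-1}\|_{L^{p_0}\to L^{p_0'}}\les1,\qquad z\in\mathbb C\setminus[0,\infty),
\end{equation}
which also holds for the boundary values. For $m=1$ this is the theorem of Kenig, Ruiz and Sogge \cite{KRS}. For $m>1$, scale to $|z|=1$. Large frequencies are handled by fractional integration. At bounded frequencies, factor $|\xi|^{2m}-z$ and use the case $m=1$ and Bernstein's inequality. Note that $V\in L^{n/2m}$ maps $L^{p_0'}$ to $L^{p_0}$.

We will expand the distorted plane waves in the following spaces. For $\Lambda\ge1$ dyadic or $\Lambda=\infty$, let $\Omega_\Lambda=\{|\xi|<\Lambda\}$. Given a subset of the unit ball of $L^\infty(\R^n\times\Omega_\Lambda)$, the space it \emph{generates} is the normed space whose unit ball is its weak-$*$ closed absolutely convex hull. This ball is weak-$*$ compact, so the space is complete, and its norm dominates the $L^\infty$ norm. We use two facts repeatedly. By the Hahn--Banach theorem, an integral of generators against a finite measure has norm at most the total variation. Also, for a linear map that is continuous from the weak-$*$ topology to distributions, a norm bound need only be checked on generators.

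The letter $\Pi$ denotes a half-space or $\R^n$, and $g$ denotes a Euclidean isometry $gx=Ox+y$. Fix $\beta_0>\beta_*$, with $\beta_0<\beta$ when $\beta$ is given.
\begin{itemize}
\item $\mS$ is generated on $\R^n\times\R^n$ by the functions $\one_\Pi(x)e^{i\xi\cdot gx}$.
\item For $\Lambda<\infty$, $\mS_\Lambda$ is generated on $\R^n\times\Omega_\Lambda$ by the same functions together with the functions $b(x)e^{i\xi\cdot gx}$, where $|b(x)|\le\la x\ra^{-\beta_0}$.
\end{itemize}
The maps
\begin{equation}\label{action}
\vp(x,\xi)\mapsto e^{iy\cdot\xi}\vp(x,O^T\xi)
\end{equation}
are isometries of both spaces. Hence multiplication by the Fourier transform $\widehat\nu(\xi)$ of a finite measure has norm at most $\|\nu\|$. For Schwartz $f$ with $\supp\widehat f\subset\Omega_\Lambda$, put
$$
\Op(\vp)f(x)=(2\pi)^{-n}\int\vp(x,\xi)\widehat f(\xi)\,d\xi .
$$
A generator $b(x)e^{i\xi\cdot gx}$ gives $b(x)f(gx)$. So in either space
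\begin{equation}\label{op}
\|\Op(\vp)f\|_p\le\|\vp\|\,\|f\|_p,\qquad1\le p\le\infty .
\end{equation}

For $V\in L_c^\infty$ define
$$
T_V\vp(\cdot,\xi)=R(|\xi|)\big(V\vp(\cdot,\xi)\big).
$$
This map is weak-$*$ continuous in the above sense. Since $R(|\xi|)$ depends only on $|\xi|$, it commutes with \eqref{action}. It also commutes with multiplication by functions of $\xi$.

\begin{prop}\label{prop:born}
Let $a$ be allowed and $\Lambda<\infty$. If $V\in C_c^\infty$, then
$$
\|T_V\|_{\mS\to\mS}\les\|V\|_{\mV_a},\qquad\|T_V\|_{\mS_\Lambda\to\mS_\Lambda}\les_\Lambda\|V\|_{\mV_a}.
$$
If $V\in L_c^\infty$, then $\|T_V\|_{\mS_\Lambda\to\mS_\Lambda}\les_\Lambda\|\la x\ra^{\beta_0}V\|_\infty$.
\end{prop}

Say that a real potential is of \emph{type A} if $|V|\les\la x\ra^{-\beta}$ with $\beta>\beta_0$, and of \emph{type B} if $V\in\mV_a$. A potential of type A is the limit of its truncations in the norm $\|\la x\ra^{\beta_0}\cdot\|_\infty$. One of type B is a limit of $C_c^\infty$ functions in $\mV_a$. Both norms dominate the $L^{n/2m}$ norm. We define $T_V$ as the corresponding limit in operator norm, and study the Lippmann--Schwinger equation
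\begin{equation}\label{LS}
(I+T_V)\vp=\zeta(\xi)e^{ix\cdot\xi},
\end{equation}
where $\zeta$ is a smooth bounded cut-off.

\begin{lemma}\label{lem:ident}
Let $V$ be of type A or B and let $\vp$ solve \eqref{LS}. Assume either that $\vp\in\mS_\Lambda$ and $\supp\zeta\subset\Omega_{\Lambda/4}$, or that $V$ is of type B and $\vp\in\mS$. Then the limit defining $W$ exists on the range of $\zeta(D)$, the operator $W\zeta(D)$ extends $\Op(\vp)$, and it is bounded on $L^p$ for $1\le p\le\infty$.
\end{lemma}

\begin{prop}\label{prop:local}
Let $V$ be of type A or B and $|\xi_0|<\Lambda<\infty$. If $\xi_0=0$, assume that zero is regular. Otherwise assume that $|\xi_0|^{2m}$ is not an eigenvalue of $H$. Then \eqref{LS} has a solution in $\mS_\Lambda$ for every $\zeta$ supported in a sufficiently small neighborhood of $\xi_0$.
\end{prop}

\begin{prop}\label{prop:high}
Let $V$ be of type B. If $M$ is large, then \eqref{LS} with $\zeta=1-\chi_0(\cdot/M)$ has a solution in $\mS$.
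\end{prop}

\begin{prop}\label{prop:end}
Let $m>1$, let $n\ge4m-1$ be odd, and let $V$ be as in Theorem~\ref{thm:full}. If $M$ is large and dyadic, then $W(1-\chi_0(D/M))$ is bounded on $L^p$ for $1\le p\le\infty$.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:low}, \ref{thm:full} and \ref{thm:crit}]
Let $V$ be of type A or B, and assume the spectral hypotheses of Theorem~\ref{thm:low}. For $\Lambda$ large, Proposition~\ref{prop:local} and a finite partition of unity give a solution $\vp\in\mS_\Lambda$ of \eqref{LS} with $\zeta(\xi)=\chi(|\xi|^{2m})$. By Lemma~\ref{lem:ident}, $W\chi(H_0)$ is bounded on every $L^p$. Together with Proposition~\ref{prop:high}, this proves Theorem~\ref{thm:crit}.

If $V$ is of type A, the integral defining $T_V$ converges absolutely by \eqref{kernel}, and $VL^\infty\subset\la x\ra^{-\sigma}L^2$ for some $\sigma>\frac12$. The limiting absorption principle \cite{Agm} then gives $T_V\vp=\zeta\,\mR_V^+(|\xi|^{2m})Ve_\xi$ for almost every $\xi$. Since $\mR_V^+V$ commutes with $\mR_0^+V$, we get $W_{low,k}=\Op(T_V^{2k+1}\vp)$. Now Proposition~\ref{prop:born} and \eqref{op} finish the proof of Theorem~\ref{thm:low}.

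Let $V$ be as in Theorem~\ref{thm:full}. If $m>1$ and $n\ge4m-1$ is odd, use Theorem~\ref{thm:low} and Proposition~\ref{prop:end}. In the remaining cases take $a=0$ if $n<4m-1$, take $a=\alpha$ if $m=1$, and take $a$ slightly larger than $\alpha$ otherwise. Then $2m+a<\beta$. A smooth dyadic partition gives $V=\sum_{j\ge0}V_j$, with $V_j$ supported in $|x|\le2^{j+1}$ and $\|V_j\|_{H^a}\les2^{j(n/2-\beta)}$. Hence $V\in\mV_a$, and Theorem~\ref{thm:crit} applies.
\end{proof}

\section{Proof of Proposition~\ref{prop:born}}\label{sec:born}

Put $\Gamma(F)(x,\xi)=R(|\xi|)(Fe_\xi)(x)$. Since $T_V$ commutes with \eqref{action}, it suffices to bound $\Gamma(V\one_\Pi)$ and $\Gamma(Vb)$. For $\omega\in S^{n-1}$ and $t\in\R$, let $\sigma_{\omega,t}x=x-2(\omega\cdot x-t)\omega$ be the reflection in the hyperplane $\omega\cdot x=t$. Define
$$
L_F(t,\omega)=\frac i{(2\pi)^n}\int_0^\infty\widehat F(\varrho\omega)\varrho^{n-2}e^{i\varrho t}\,d\varrho,\qquad
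c_\mu(F)=\mu^{2-2m}\|L_{P_\mu F}\|_{L^1(\R\times S^{n-1})},
$$
where the first integral is a distribution in $t$. Let $N(F)=\|L_F\|_{L^1}$ if $m=1$, and $N(F)=\sum_\mu c_\mu(F)$ if $m>1$. In both cases $N(F)\le\sum_\mu c_\mu(F)$, and $N$ is translation invariant. The next lemma is a form of the representations in \cite{Yaj1,EG1}.

\begin{lemma}\label{lem:yaj}
Let $F$ be bounded and rapidly decreasing, with $N(F)<\infty$. If $m=1$, then
\begin{equation}\label{yaj1}
\Gamma(F)=\iint L_F(t,\omega)\one_{\{\omega\cdot x>t\}}e^{i\xi\cdot\sigma_{\omega,t}x}\,dt\,d\omega .
\end{equation}
If $m>1$, then $\Gamma(F)=\sum_\mu\Gamma(P_\mu F)$, and there is a fixed $h\in L^1(\R^{2n})$ such that
\begin{equation}\label{yaj2}
\Gamma(P_\mu F)=\mu^{2-2m}\int h(y,w)L_{P_\mu F}\big(t-\tfrac{\omega\cdot w}\mu,\omega\big)\one_{\{\omega\cdot x>t\}}e^{i\xi\cdot(\sigma_{\omega,t}x-y/\mu)}\,dt\,d\omega\,dy\,dw .
\end{equation}
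In both cases $\|\Gamma(F)\|_{\mS}\les N(F)$. If $m>1$, we also have
\begin{equation}\label{gain}
\|\widetilde\psi(\xi/\lambda)\Gamma(P_\mu F)\|_{\mS}\les\min(1,\mu/\lambda)^2c_\mu(F).
\end{equation}
Formulas \eqref{yaj2} and \eqref{gain} do not require $N(F)<\infty$.
\end{lemma}

\begin{proof}
First let $\widehat F\in C_c^\infty(\R^n\setminus\{0\})$. Put
$$
q(\xi,k)=\Big(\sum_{l=0}^{m-1}|\xi+k|^{2l}|\xi|^{2m-2-2l}\Big)^{-1}.
$$
This function is smooth and positive for $k\ne0$. For $k=\varrho\omega$ we have
$$
\frac1{|\xi+k|^{2m}-|\xi|^{2m}-i0}=\frac{q(\xi,k)}{\varrho(\varrho+2\omega\cdot\xi-i0)}
=\lim_{\eps\downarrow0}\frac{iq(\xi,k)}\varrho\int_0^\infty e^{-i\tau(\varrho+2\omega\cdot\xi)-\eps\tau}\,d\tau .
$$
Multiply by $(2\pi)^{-n}e^{i(\xi+k)\cdot x}\widehat F(k)$ and integrate in polar coordinates. When $m=1$ we have $q=1$, and we obtain
$$
\Gamma(F)=\int_{S^{n-1}}\int_0^\infty L_F(\omega\cdot x-\tau,\omega)e^{i\xi\cdot(x-2\tau\omega)}\,d\tau\,d\omega .
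$$
The substitution $t=\omega\cdot x-\tau$ gives \eqref{yaj1}.

When $m>1$, the function $\widetilde\psi(k)q(\xi,k)$ is compactly supported in $k$ and is a symbol of order $2-2m\leq-2$ in $\xi$. Its piece on $|\xi|\approx2^l$, $l\ge0$, has Fourier transform of $L^1$ norm $O(2^{-2l})$. Therefore
$$
\widetilde\psi(k)q(\xi,k)=\iint h(y,w)e^{-iy\cdot\xi-iw\cdot k}\,dy\,dw,\qquad h\in L^1 .
$$
By the homogeneity of $q$, the previous computation gives \eqref{yaj2}. Including the factor $\widetilde\psi(\mu\xi/\lambda)$ in the definition of $h$ gives \eqref{gain}.

For general $F$, apply this to $F_M=\sum_{1/M\le\mu\le M}P_\mu F$. We have $F_M\to F$ in $L^p$ for all $1<p<\infty$, so $\Gamma(F_M)\to\Gamma(F)$ locally uniformly by \eqref{kernel}. When $m=1$ we also have $L_{F_M}\to L_F$ in $L^1$, because $L_F$ is integrable and has mean zero in $t$.
\end{proof}

The next estimate uses no derivatives in one chosen direction. This is what allows the iteration.

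\begin{lemma}\label{lem:tang}
Let $F\in L^2$ be supported in $|x|\le r$. Let $D'$ be the component of $D$ parallel to a fixed hyperplane, and let $0\le\gamma<\frac{n-1}2$. Then
\begin{align}
c_\mu(F)&\les\mu^{n-2m}\|F\|_1,\label{c1}\\
c_\mu(F)&\les\mu^{n-2m}\la\mu r\ra^{-n-2}\|F\|_1+r^{\frac12}\mu^{\alpha-\gamma}\big\||D'|^\gamma P_\mu F\big\|_2 .\label{c2}
\end{align}
The first term in \eqref{c2} bounds the contribution of $|t|>2r$. Moreover, if $a$ is allowed and $V\in\mV_a\cap L^1$, then
\begin{equation}\label{half}
\sup_\Pi N(V\one_\Pi)\les\|V\|_{\mV_a}.
\end{equation}
\end{lemma}

\begin{proof}
The Radon transform of $F$ in the direction $\omega$ is supported in $[-r,r]$ and has $L^1$ norm at most $\|F\|_1$. The function $L_{P_\mu F}(\cdot,\omega)$ is its convolution with $\mu^{n-1}\kappa(\mu\,\cdot)$, for a fixed Schwartz function $\kappa$. This gives \eqref{c1} and the bound for $|t|>2r$.

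Let $\omega'$ be the tangential component of $\omega$. Since $2\gamma<n-1$, the function $|\omega'|^{-2\gamma}$ is integrable on $S^{n-1}$. By Cauchy--Schwarz and Plancherel's theorem in $t$,
\begin{align*}
\|L_{P_\mu F}\|_{L^1(|t|\le2r)}
&\les r^{\frac12}\Big(\iint|\omega'|^{2\gamma}|\widehat{P_\mu F}(\varrho\omega)|^2\varrho^{2n-4}\,d\varrho\,d\omega\Big)^{\frac12}\\
&\approx r^{\frac12}\big\||D|^{\frac{n-3}2-\gamma}|D'|^\gamma P_\mu F\big\|_2 .
\end{align*}
Since $\frac{n-3}2+2-2m=\alpha$, this proves \eqref{c2}.

For \eqref{half}, first let $V$ be supported in a ball of radius $r$, which we may center at the origin. Let $F=V\one_\Pi$, and take $D'$ parallel to $\partial\Pi$. Then $|D'|^a$ commutes with $\one_\Pi$. Using also Sobolev embedding, we get
$$
\big\||D'|^aF\big\|_2\le\|V\|_{\dot H^a},\qquad\|F\|_1\les r^{\frac n2+a}\|V\|_{\dot H^a}.
$$
If $a>\alpha$, sum \eqref{c1} over $\mu\le1/r$, and sum \eqref{c2} with $\gamma=a$ over $\mu>1/r$. This gives $N(F)\les r^{2m+a-n/2}\|V\|_{\dot H^a}$.

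If $m=1$ and $a=\alpha=\frac{n-3}2$, we omit $P_\mu$ from the argument above. The region $|t|\le2r$ contributes $\les r^{1/2}\||D'|^aF\|_2$. For $|t|>2r$ we have $|L_F|\les|t|^{1-n}\|F\|_1$, since the convolution kernel is now a multiple of $(t+i0)^{1-n}$. The same bound for $N(F)$ follows.

Finally let $V=\sum V_j$. The series $\sum_jL_{V_j\one_\Pi}$ (or $\sum_jL_{P_\mu(V_j\one_\Pi)}$ if $m>1$) converges in $L^1$, so the corresponding series of Fourier transforms converges in $L^1_{loc}(\R^n\setminus\{0\})$. Since $\sum V_j$ converges to $V$ in $L^{n/2m}$, the sum is $L_{V\one_\Pi}$ (or $L_{P_\mu(V\one_\Pi)}$). The triangle inequality gives \eqref{half}.
\end{proof}

Frequencies of $F$ much larger than $|\xi|$ need no smoothness at all.

\begin{lemma}\label{lem:ell}
Let $F\in L_c^\infty$ and $F^\sharp=(1-\chi_0(D/8\Lambda))F$. For $|\xi|<\Lambda$ we have $\Gamma(F^\sharp)=\int b_y(x)e^{i\xi\cdot(x-y/\Lambda)}\,dy$, where for every $J$, uniformly in $\Lambda$,
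$$
|b_y(x)|\les_J\la y\ra^{-n-1}\int|w|^{2m-n}\la\Lambda w\ra^{-J}|F(x-w)|\,dw .
$$
\end{lemma}

\begin{proof}
By scaling we may take $\Lambda=1$. The function
$$
\frac{\chi_0(\xi)(1-\chi_0(k/8))}{|\xi+k|^{2m}-|\xi|^{2m}}
$$
is smooth, compactly supported in $\xi$, and a symbol of order $-2m$ in $k$. So it equals $\iint\mathcal E(y,w)e^{-iy\cdot\xi-iw\cdot k}\,dy\,dw$ with $|\mathcal E(y,w)|\les\la y\ra^{-n-1}|w|^{2m-n}\la w\ra^{-J}$. Take $b_y=\mathcal E(y,\cdot)*F$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:born}]
For $V\in C_c^\infty$, Lemma~\ref{lem:yaj} and \eqref{half} give $\|\Gamma(V\one_\Pi)\|_{\mS}\les\|V\|_{\mV_a}$. This proves the bound on $\mS$. It also handles the half-space generators in the second bound.

For $F\in L_c^\infty$, fix $J>\beta_0+2m$ and let
$$
[F]=\sup_x\la x\ra^{\beta_0}\int|w|^{2m-n}\la w\ra^{-J}|F(x-w)|\,dw .
$$
Lemma~\ref{lem:ell} gives $\|\Gamma(F^\sharp)\|_{\mS_\Lambda}\les[F]$. Every derivative of the Schwartz function $F-F^\sharp$ is $O_\Lambda([F]\la x\ra^{-\beta_0})$. Choose an allowed $a'$ with $2m+a'<\beta_0$. A dyadic partition shows that $\|F-F^\sharp\|_{\mV_{a'}}\les_\Lambda[F]$. By Lemma~\ref{lem:yaj} and \eqref{half}, we conclude that $\|\Gamma(F)\|_{\mS_\Lambda}\les_\Lambda[F]$.

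If $|b|\le1$, then $[Vb]\les\|\la x\ra^{\beta_0}V\|_\infty$. If $|b|\le\la x\ra^{-\beta_0}$, then $[Vb]\les\|V\|_{\mV_a}$ by \eqref{kato}. This covers the remaining generators.
\end{proof}

\section{Proofs of Propositions~\ref{prop:local} and \ref{prop:high}}\label{sec:inv}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $\lambda_0=|\xi_0|$. Write $V=V_0+V_1$, where $V_0\in L_c^\infty$ is one of the real approximants of $V$. Take it so close to $V$ that $\|T_{V_1}\|_{\mS_\Lambda\to\mS_\Lambda}\le\frac14$ and, by \eqref{krs}, $(H_0-z)^{-1}V_1$ has norm at most $\frac14$ on $L^{p_0'}$ for all $z$. Let $V_1^{(l)}\in L_c^\infty$ approximate $V_1$, and let $B$ be a ball containing $\supp V_0$.

Put $H_1=H_0+V_1$. The Born series for $(H_1-z)^{-1}:L^{p_0}\to L^{p_0'}$ converges uniformly in $z$. For $F,F'\in L_c^\infty$, the function $\la(H_1-z)^{-1}F,F'\ra$ is a uniform limit of finite Born sums built from $V_1^{(l)}$. It therefore extends continuously to $\operatorname{Im}z\ge0$. Let $R_1(\lambda)$ denote the boundary value at $\lambda^{2m}+i0$.

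\emph{Reduction to $B$.} Let $Y$ be the space generated on $B\times\Omega_\Lambda$ by the functions $b(x)e^{iy\cdot\xi}$ with $|b|\le1$. On $\Omega_\Lambda$ we can write $e^{i\xi\cdot Ox}=\int\kappa(y-Ox)e^{iy\cdot\xi}\,dy$ with $\kappa$ Schwartz, and $\sup_{x\in B}|\kappa(y-Ox)|$ is integrable in $y$, uniformly in $O$. Hence restriction $\mS_\Lambda\to Y$ and extension by zero $Y\to\mS_\Lambda$ are bounded. On $Y$ define
$$
\mK=\one_B(I+T_{V_1})^{-1}T_{V_0},\qquad\mK_l=\one_B\sum_{k=0}^l(-T_{V_1^{(l)}})^kT_{V_0}.
$$
Then $\mK_l\to\mK$ in norm.

For each $\xi$, the operator $\mK_l$ acts by a compact integral operator $K_l(|\xi|)$ on $L^\infty(B)$, which is norm continuous in $|\xi|$. Testing on functions independent of $\xi$ shows that $K_l(\lambda)$ is Cauchy, uniformly for $0\le\lambda<\Lambda$. Its limit is the compact operator $K(\lambda)=\one_BR_1(\lambda)V_0$. All these operators are adjoints of operators on $L^1(B)$. Any such adjoint acts on $Y$, in the $x$ variable, with at most its $L^\infty$ operator norm.

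\emph{Freezing the frequency.} Let $\rho_\delta(\xi)=\chi_0((\xi-\xi_0)/\delta)$. We claim that
\begin{equation}\label{freeze}
\|\rho_\delta(\mK-K(\lambda_0))\|_{Y\to Y}\to0\qquad\text{as }\delta\to0 .
\end{equation}
Multiplication by $\rho_\delta$ is bounded uniformly in $\delta$, so it suffices to prove this for $\mK_l$ and $K_l(\lambda_0)$ with $l$ fixed. All spatial variables then lie in a bounded set. By \eqref{kernel}, for $\xi\neq\xi_0$ near $\xi_0$,
$$
\big\|\nabla_\xi^k\big(K_l(|\xi|)-K_l(\lambda_0)\big)\big\|_{L^\infty\to L^\infty}\les_{k,l}|\xi-\xi_0|^{1-k},\qquad k\geq0 .
$$
A dyadic decomposition in $|\xi-\xi_0|$ gives $\rho_\delta(\xi)(K_l(|\xi|)-K_l(\lambda_0))=\int e^{iy\cdot\xi}M_y\,dy$ with $\int\|M_y\|\,dy\les_l\delta$. This proves \eqref{freeze}.

\emph{Invertibility of $I+K(\lambda_0)$.} By compactness it suffices to prove injectivity. Suppose $f+K(\lambda_0)f=0$. Put $F=-V_0f$ and $u=R_1(\lambda_0)F\in L^{p_0'}$. Then $u=f$ on $B$, so $F=-V_0u$ and $Hu=\lambda_0^{2m}u$ in distributions. If $\lambda_0=0$, regularity gives $u=0$.

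For $\lambda_0>0$ we adapt an idea of Goldberg and Schlag \cite{GS}. The function $G(\lambda)=\operatorname{Im}\la R_1(\lambda)F,F\ra\ge0$ is $\pi$ times the spectral density of $F$ for $H_1$ at the energy $\lambda^{2m}$. Since $V_0$ is real, $G(\lambda_0)=0$. We have
$$
\la R_1(|\xi|)F,F\ra=-\int_B(\mK f)(x,\xi)\overline{F(x)}\,dx,\qquad\mK f\in Y .
$$
Pairing a generator of $Y$ with $F$ gives the Fourier transform of a measure of norm at most $\|F\|_1$. By weak-$*$ compactness, the same is true on $\Omega_\Lambda$ for the whole unit ball of $Y$. So $G(|\xi|)$ agrees on $\Omega_\Lambda$ with the Fourier transform of a finite measure.

Take $0\le\theta\in C_c^\infty(0,\Lambda)$ equal to one near $\lambda_0$. Since $n\ge3$, Lemma~\ref{lem:radial} gives $\theta G(\lambda)=\int e^{i\lambda t}v(t)\,dt$ with $tv\in L^1$. Using $G(\lambda_0)=0$, we get
$$
\int_\R\frac{\theta G(\lambda_0+\tau)+\theta G(\lambda_0-\tau)}{\tau^2}\,d\tau
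\le\iint|v(t)|\frac{2-2\cos t\tau}{\tau^2}\,d\tau\,dt=2\pi\|tv\|_1<\infty .
$$
By the spectral theorem, $(H_1-\lambda_0^{2m}-i\eps)^{-1}F$ converges in $L^2$ as $\eps\downarrow0$. Its limit is $u$. Thus $u$ lies in the domain of $H$, and $u=0$ because $\lambda_0^{2m}$ is not an eigenvalue. In both cases $f=0$.

\emph{Conclusion.} The inverse of $I+K(\lambda_0)$ is again an adjoint, so it is bounded on $Y$. By \eqref{freeze}, the operator $\mathcal A=I+K(\lambda_0)+\rho_\delta(\mK-K(\lambda_0))$ is invertible on $Y$ for small $\delta$. Let $\zeta$ be supported where $\rho_\delta=1$. Put
$$
\vp_1=\zeta\,(I+T_{V_1})^{-1}e^{ix\cdot\xi},\qquad\vp_B=\mathcal A^{-1}\one_B\vp_1,\qquad
\vp=\vp_1-(I+T_{V_1})^{-1}T_{V_0}\vp_B .
$$
Since $\mathcal A$ commutes with $\zeta$ and $\zeta\mathcal A=\zeta(I+\mK)$, we have $(I+\mK)\vp_B=\one_B\vp_1$. Hence $\one_B\vp=\vp_B$. Applying $I+T_{V_1}$ to $\vp$ now gives \eqref{LS}.
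\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:high}]
Let $Q_M$ be multiplication by $1-\chi_0(\xi/M)$. These operators are uniformly bounded on $\mS$, and they commute with $T_V$ and with \eqref{action}. We claim that
\begin{equation}\label{RL}
\|Q_MT_V^{n+1}\|_{\mS\to\mS}\to0\qquad\text{as }M\to\infty .
\end{equation}
Since $Q_{M/2}Q_M=Q_M$, it follows that $\sum_k(-T_V)^kQ_Me^{ix\cdot\xi}$ converges in $\mS$ for large $M$. The sum is the required solution.

By Proposition~\ref{prop:born}, it suffices to prove \eqref{RL} for $V\in C_c^\infty$. We must then show that $Q_MT_V^n\Gamma(V\one_\Pi)\to0$ uniformly in $\Pi$. Use \eqref{c1} for small $\mu$, and \eqref{c2} with $\max(\alpha,0)<\gamma<\frac{n-1}2$ for large $\mu$. This shows that $\sum_\mu c_\mu(V\one_\Pi)$ converges uniformly in $\Pi$. The functions $V\one_\Pi$ form a precompact set in $L^1$, so by \eqref{c1} they form a totally bounded set for $N$. Hence $\{\Gamma(V\one_\Pi)\}$ is precompact in $\mS$, and it is enough to prove convergence for each fixed $\Pi$.

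Suppose that an element of $\mS$ has the form
\begin{equation}\label{ac}
\int\!\!\int_{\R^n}c(\vartheta,y)\one_{\Pi_\vartheta}(x)e^{i\xi\cdot(g_\vartheta x+y)}\,dy\,d\vartheta,\qquad c\in L^1(dy\,d\vartheta),
\end{equation}
where $\vartheta$ ranges over an auxiliary measure space. Multiplication by $\chi_0(\xi/M)$ convolves $c$ in $y$ with an approximate identity. So $Q_M$ applied to this element tends to zero in $\mS$. If $m>1$, then $\Gamma(V\one_\Pi)$ has the form \eqref{ac} by \eqref{yaj2}, and we are done.

Let $m=1$. Write $\sigma_k=\sigma_{\omega_k,t_k}$, $\Pi_k=\{\omega_k\cdot x>t_k\}$ and $\Pi_0=\Pi$. Iterating \eqref{yaj1} gives
$$
T_V^n\Gamma(V\one_\Pi)=\int\prod_{k=1}^{n+1}L_{V\one_{\Pi_{k-1}}}(t_k,\omega_k)\;\one_{\Pi_{n+1}}(x)e^{i\xi\cdot\sigma_1\cdots\sigma_{n+1}x}\,d\vec t\,d\vec\omega .
$$
The product is integrable by \eqref{half}. Let $S_k=\sigma_{\omega_k,0}$. Then
$$
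\sigma_1\cdots\sigma_nx=S_1\cdots S_nx+y,\qquad y=2\sum_{k=1}^nt_kS_1\cdots S_{k-1}\omega_k .
$$
The vector $S_1\cdots S_{k-1}\omega_k$ differs from $\omega_k$ by a linear combination of $\omega_1,\dots,\omega_{k-1}$. So $(t_1,\dots,t_n)\mapsto y$ is invertible whenever $\omega_1,\dots,\omega_n$ are linearly independent, which holds almost everywhere. This change of variables puts the integral in the form \eqref{ac}.
\end{proof}

\section{Proof of Proposition~\ref{prop:end}}\label{sec:end}

In this section $m>1$, $\alpha$ is a nonnegative integer, and $\beta_*=\frac{n+1}2$. The numbers $c_\mu(V)$ are now only known to be square summable. We show that this suffices for the Born terms of order at least two, and we treat the first term separately.

Call a real function a \emph{block} if, for some $r\ge2$, it is supported in $|x|\le r$ and its derivatives of orders $0,\dots,\alpha$ are bounded by $r^{-\beta_0}$. A block has $H^\alpha$ norm $\les r^{-1/2}$. The potential $V$ is a linear combination of blocks with summable coefficients. It therefore suffices to prove the next two lemmas for blocks, with uniform constants. If $F$ is supported in $|x|\le2r$ and $|F|\les r^{-\beta_0}$, then Lemma~\ref{lem:tang} gives
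\begin{equation}\label{block}
\sum_{\mu\le1}c_\mu(F)\les r^{\beta_*-\beta_0}\log r\les1,\qquad
c_\mu(F)\les\mu^{-4}+r^{\frac12}\mu^{\alpha-\gamma}\big\||D'|^\gamma P_\mu F\big\|_2\quad(\mu>1).
\end{equation}

For dyadic $\lambda\ge1$, let $\mS^{(\lambda)}$ be generated on $\R^n\times\R^n$ by the generators of $\mS$ and the functions $b(x)e^{i\xi\cdot gx}$ with $|b|\le\lambda^{-\alpha-1}\la x\ra^{-\beta_0}$. The bound \eqref{op} holds in this space too.

\begin{lemma}\label{lem:l2}
Let $d_\lambda$ be the norm of $\widetilde\psi(\xi/\lambda)T_V$ on $\mS^{(\lambda)}$. Then $\sum_{\lambda\ge1}d_\lambda^2<\infty$.
\end{lemma}

\begin{proof}
Let $V$ be a block, and let $E(F)$ denote the norm of $\widetilde\psi(\xi/\lambda)\Gamma(F)$ in $\mS^{(\lambda)}$. We can bound $E(F)$ by summing \eqref{gain} over all $\mu$. Alternatively, Lemma~\ref{lem:ell} with $\Lambda=4\lambda$ gives
\begin{equation}\label{E}
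E(F)\les\lambda^{\alpha+1-2m}\|\la x\ra^{\beta_0}F\|_\infty+\sum_{\mu\le32\lambda}(\mu/\lambda)^2c_\mu(F).
\end{equation}
If $|b|\le\lambda^{-\alpha-1}$, then \eqref{E} and \eqref{block} with $\gamma=0$ give $E(Vb)\les\lambda^{-1}$.

For the half-space generators, take $\theta\in C_c^\infty(|x|<1)$ with $\widehat\theta(k)=1+O(|k|^{\alpha+1})$. Let $V'=\widehat\theta(D/\lambda)V$ and $V''=V-V'$. Then $|V''|\les\lambda^{-\alpha}r^{-\beta_0}$. Summing \eqref{gain} and using \eqref{block} with $\gamma=\alpha+\frac12$, we get
$$
E(V'\one_\Pi)\les\lambda^{-2}+r^{\frac12}\lambda^{-\frac12}\|V'\|_{H^{\alpha+1/2}}.
$$
Multiplication by $\one_\Pi$ is bounded on $H^\sigma$ for $|\sigma|<\frac12$, \cite{Str}. So \eqref{E} and \eqref{block} with $\gamma=0$ give
$$
E(V''\one_\Pi)\les\lambda^{-2}+r^{\frac12}\lambda^{\alpha+\frac14}\|V''\|_{H^{-1/4}}.
$$
Both bounds are independent of $\Pi$. Since
$$
\sum_{\lambda\ge1}\Big(\lambda^{-1}|\widehat\theta(k/\lambda)|^2\la k\ra^{2\alpha+1}+\lambda^{2\alpha+\frac12}|1-\widehat\theta(k/\lambda)|^2\la k\ra^{-\frac12}\Big)\les\la k\ra^{2\alpha},
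$$
we conclude that $\sum d_\lambda^2\les1+r\|V\|_{H^\alpha}^2\les1$.
\end{proof}

Let $\mD$ be the set of functions $f$ with $\widehat f\in C_c^\infty(\R^n\setminus\{0\})$.

\begin{lemma}\label{lem:first}
The operator $W_1=\Op(\Gamma(V))$ satisfies $\|W_1f\|_p\les\|f\|_p$ for $f\in\mD$ and $p=1,\infty$.
\end{lemma}

\begin{proof}
Let $V$ be a block. By \eqref{time} below, $W_1=i\int_0^\infty e^{-i\tau H_0}Ve^{i\tau H_0}\,d\tau$, which is skew-symmetric on $\mD$. Since $\mD$ is dense in $C_0(\R^n)$, it suffices to treat $p=\infty$. Let $\|f\|_\infty=1$, and decompose $V=\sum P_\mu V$. The terms with $\mu\le1$ are summable by \eqref{block}.

For $\mu>1$, the function $\chi_0(16\xi/\mu)\psi(k/\mu)(|\xi+k|^{2m}-|\xi|^{2m})^{-1}$ is $\mu^{-2m}$ times a dilate of a fixed test function. Hence $\Op(\Gamma(P_\mu V))\chi_0(16D/\mu)f=O(\mu^{-2m})$, which is summable. By \eqref{yaj2}, what remains is
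\begin{equation}\label{main}
\int_{\R^n}\sum_{\mu>1}\iint_{t<\omega\cdot x}\mu^{2-2m}L_{P_\mu V}\big(t-\tfrac{\omega\cdot w}\mu,\omega\big)\,[h_w(D/\mu)f](\sigma_{\omega,t}x)\,dt\,d\omega\,dw,
\end{equation}
where $h_w(\xi)=(1-\chi_0(16\xi))\int h(y,w)e^{-iy\cdot\xi}\,dy$.

The function $h_w$ vanishes near zero and is a symbol of order $2-2m$, with seminorms decreasing rapidly in $w$. So the square function $S_wf=(\sum_{\mu>1}|h_w(D/\mu)f|^2)^{1/2}$ is bounded on $L^{4n}$, and its kernel decays rapidly for $|x|\geq1$. For every unit cube $Q$ it follows that $\|S_wf\|_{L^{4n}(Q)}\les\la w\ra^{-n-1}$.

Put $\ell=(2+|w|)r$. The region $|t|>\ell$ contributes $O(\sum\mu^{-4})$ to \eqref{main}, by Lemma~\ref{lem:tang}. On $|t|\le\ell$ we use Cauchy--Schwarz in $(\mu,t,\omega)$ and the bound
$$
\sum_{\mu>1}\|\mu^{2-2m}L_{P_\mu V}\|_2^2\les\|V\|_{H^\alpha}^2\les r^{-1}.
$$
The lemma then follows by applying to $G=(S_wf)^2$ the inequality
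\begin{equation}\label{shell}
\iint_{|t|\le\ell,\ t<\omega\cdot x}|G(\sigma_{\omega,t}x)|\,dt\,d\omega\les\ell\,\sup_Q\|G\|_{L^{2n}(Q)}.
\end{equation}

To prove \eqref{shell}, substitute $y=\sigma_{\omega,t}x$. Then $dt\,d\omega=c|x-y|^{1-n}\,dy$, and on the region of integration
$$
\big||y|^2-|x|^2\big|\le2\ell|x-y|,\qquad|x-y|\le2(|x|+\ell).
$$
The part $|x-y|\le1$ is bounded by H\"older's inequality. On the part $|x-y|\approx\varrho\ge1$ we have $||y|-|x||\les\delta_\varrho:=\ell\varrho/(|x|+\ell)$. This set meets $O(\varrho^{n-1}\max(1,\delta_\varrho))$ cubes of the unit lattice, each in measure $O(\min(1,\delta_\varrho))$. By H\"older's inequality it contributes $\les(\delta_\varrho+\delta_\varrho^{1-\frac1{2n}})\sup_Q\|G\|_{L^{2n}(Q)}$. Summing over dyadic $\varrho\les|x|+\ell$ gives \eqref{shell}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:end}]
Choose $M$ so that $d_\lambda\le\frac12$ for $\lambda>M$. For such $\lambda$, the series $\sum_k(-\widetilde\psi(\xi/\lambda)T_V)^k\psi(\xi/\lambda)e^{ix\cdot\xi}$ converges in $\mS^{(\lambda)}$ and solves \eqref{LS} with $\zeta=\psi(\cdot/\lambda)$. Its restriction lies in $\mS_{16\lambda}$. By Lemma~\ref{lem:ident} and \eqref{op},
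$$
\|WP_\lambda-(I-W_1)P_\lambda\|_{L^p\to L^p}\les d_\lambda^2 .
$$
Lemmas~\ref{lem:l2} and \ref{lem:first} show that $W\sum_{M<\lambda\le M'}P_\lambda$ is bounded on $L^1$ and $L^\infty$, uniformly in $M'$. Interpolate and let $M'\to\infty$.
\end{proof}

\section{Counterexamples}\label{sec:counter}

We prove Theorem~\ref{thm:sharp} by a category argument, in the spirit of \cite{GV,EGG}. All potentials in this section are real and radial.

For i), let $X$ be the completion of the radial test functions in the norm $\|\la x\ra^{\beta_*}V\|_{C^s}+\|V\|_{n/2m}$, and let $Z=\{V\le0:\|V\|_X\le\eps\}$. Let $\chi$ be one of the functions $\chi_0(2^lE)$, $l\in\mathbb N$. For ii), let $X$ consist of the radial $C^s$ functions supported in $\mathbb A=\{1\le|x|\le2\}$, let $Z=\{\|V\|_X\le\eps\}$, and let $\chi=1$.

If $\eps$ is small, \eqref{krs} shows that $(H-z)^{-1}:L^{p_0}\to L^{p_0'}$ is uniformly bounded and depends continuously on $V\in Z$, uniformly in $z$. Also zero is regular, and $H$ has no eigenvalues. By \eqref{stat}, the isometry $W$ is weakly continuous in $V\in Z$. Hence the sets
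$$
Z_N=\{V\in Z:\ |\la W\chi(H_0)f,f'\ra|\le N\|f\|_\infty\|f'\|_1\text{ for all Schwartz }f,f'\}
$$
are closed. By Baire's theorem it suffices to show that each has empty interior in $Z$. For i), note that boundedness for one cut-off equal to one near zero implies boundedness for $\chi_0(2^l\cdot)$ with $l$ large.

Suppose that $Z_N$ has an interior point. Then there is a compactly supported $V_*$ such that $V_*+U\in Z_N$ for all sufficiently small $U\in X$, with $U\le0$ in case i). For compactly supported $V\in Z$, formula \eqref{stat} says that $W=\Op(\vp_V)$, where $\vp_V(\cdot,\xi)=(I+R(|\xi|)V)^{-1}e_\xi$ is continuous in $(x,\xi)$. If $V\in Z_N$, then for each $x$
\begin{equation}\label{meas}
\chi(|\xi|^{2m})\vp_V(x,\xi)\text{ is the Fourier transform of a measure of norm at most }N.
\end{equation}
The mean of $\vp_V$ over $|\xi|=\lambda$ is $u_\lambda^V=(I+R(\lambda)V)^{-1}j_\lambda$, where $j_\lambda(x)=j(\lambda|x|)$. We write $u_\lambda=u_\lambda^{V_*}$.

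Below, $K$ is a large integer and $\rho>0$ is a small constant independent of $K$. In case i), let $0\le\eta\le1$ be supported in $(\frac12,2^{K+1})$ and equal to one on $[1,2^K]$, with $|r^k\eta^{(k)}(r)|\les_k1$ uniformly in $K$.

\begin{proof}[Proof of i) when $n\le4m-1$]
Here $\beta_*=2m$. Let $U=-\rho K^{-2m/n}|x|^{-2m}\eta(|x|)$, so that $\|U\|_X\les\rho$. Let $V=V_*+U\le0$. The kernel of $R(0)$ is positive, so every term of $\vp_V(\cdot,0)=\sum_k(R(0)|V|)^k1$ is nonnegative. Therefore
$$
N\ge\vp_V(0,0)\ge\Phi(0)\int|x|^{2m-n}|U(x)|\,dx\gtrsim\rho K^{1-2m/n}.
$$
This is false for large $K$.
\end{proof}

\begin{proof}[Proof of i) when $n\ge4m$]
Here $\beta_*=\frac{n+1}2>2m$. Fix $\lambda_0>0$ and $\theta\in C_c^\infty(0,\infty)$ with $\theta(\lambda_0)=1$ and $\chi(\lambda^{2m})=1$ on $\supp\theta$. Fix a radial $f\in C_c^\infty$ with $\int fu_{\lambda_0}\ne0$, and put $w_\lambda=\mR_{V_*}^+(\lambda^{2m})f$. By \eqref{kernel} and \eqref{bessel}, as $r=|x|\to\infty$ we have, uniformly on $\supp\theta$,
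\begin{align*}
r^{\frac{n-1}2}u_\lambda&=A(\lambda)e^{i\lambda r}+\widetilde A(\lambda)e^{-i\lambda r}+O(r^{-1}),\\
r^{\frac{n-1}2}w_\lambda&=B(\lambda)e^{i\lambda r}+O(r^{-1}).
\end{align*}
The coefficients are continuous, and $B(\lambda)=c\lambda^\alpha\int fu_\lambda$, so $B(\lambda_0)\ne0$.

Also $A(\lambda_0)\ne0$. Indeed, $\mR_0^+-\mR_0^-$ maps radial functions to multiples of $j_\lambda$, so $u_\lambda+\mR_0^-(\lambda^{2m})V_*u_\lambda=\kappa j_\lambda$ for a scalar $\kappa$. By \eqref{krs} and the smallness of $V_*$, we have $\kappa\ne0$. Comparing outgoing parts gives $A=\kappa c_+\lambda^{-(n-1)/2}$.

We use the Wigner--von Neumann type perturbation
$$
U=-\rho\,r^{-\beta_*}\eta(r/\ell)(1+\cos2\lambda_0r).
$$
It satisfies $\|U\|_X\les\rho$ uniformly in $K$ and $\ell\ge1$. We fix $K$ and let $\ell\to\infty$. Let $V=V_*+U$ and $G(\lambda)=\int f\,(u_\lambda^V-u_\lambda)$. By the resolvent identity,
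$$
G(\lambda)=-\int w_\lambda Uu_\lambda+\int w_\lambda U\,\mR_V^+(\lambda^{2m})(Uu_\lambda).
$$
The $L^{p_0}$ norms of $Uu_\lambda$ and $Uw_\lambda$ are $O(\ell^{m-n/2})$. So the last term is $O(\ell^{2m-n})=o(\ell^{-(n-1)/2})$. Insert the asymptotics in the first term and use the Riemann--Lebesgue lemma. We obtain, pointwise and boundedly in $\tau\in\R$,
\begin{equation}\label{limit}
\ell^{\frac{n-1}2}(\theta G)(\lambda_0+\tau/\ell)\to C_0+C_1\rho\int_0^\infty r^{-\beta_*}\eta(r)e^{2i\tau r}\,dr .
\end{equation}
Here $C_0$ does not depend on $\tau$, and $C_1=\frac12|S^{n-1}|A(\lambda_0)B(\lambda_0)\ne0$ does not depend on $K$.

By \eqref{meas} and Lemma~\ref{lem:radial}, the left side of \eqref{limit} equals $\int e^{i\tau t}v_\ell(t)\,dt$, where $\int|t|^{\frac{n-1}2}|v_\ell|\,dt\les N\|f\|_1$ uniformly in $\ell$ and $K$. The functions $v_\ell$ converge in distributions, and this bound passes to the limit on $t>0$. Hence
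$$
N\|f\|_1\gtrsim|C_1|\rho\int r^{\frac{n-1}2-\beta_*}\eta(r)\,dr\gtrsim|C_1|\rho K .
$$
This is false for large $K$.
\end{proof}

\begin{proof}[Proof of ii)]
Fix a real $\eta\in C_c^\infty(1,2)$, not identically zero. With $r=|x|$, let
$$
U=\rho\,\eta(r)\sum_{k=1}^K(2^k\mu)^{-\alpha}\cos(2^{k+1}\mu r).
$$
Since $s<\alpha$, or $s=\alpha$ is not an integer, we have $\|U\|_{C^s}\les\rho$ uniformly in $K$ and $\mu\ge1$. We fix $K$ and let $\mu\to\infty$. Let $V=V_*+U$. By radial symmetry and the resolvent identity,
$$
\vp_V(0,\xi)-\vp_{V_*}(0,\xi)=G(|\xi|),\qquad G(\lambda)=-\int w_\lambda Uu_\lambda,
$$
where now $w_\lambda=(I+R(\lambda)V)^{-1}[R(\lambda)(\cdot,0)]$ on $\mathbb A$.

By the free limiting absorption principle, $R(\lambda)$ has norm $O(\la\lambda\ra^{-1})$ on $L^2(\mathbb A)$. Together with \eqref{kernel} and \eqref{bessel}, this gives $G(\lambda)=O(\mu^{-\alpha})$ for $\lambda\le1$, and
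$$
\lambda^{\frac{n-1}2}G(\lambda)=\lambda^\alpha\int_1^2U(r)(C_1e^{2i\lambda r}+C_0)\,dr+O(\lambda^{\alpha-1}\mu^{-\alpha}),\qquad\lambda\ge1,
$$
with absolute constants $C_0$ and $C_1\ne0$. Thus $\lambda^{\frac{n-1}2}G(\lambda)=O((\la\lambda\ra/\mu)^\alpha)$. Let $l$ be a nonzero integer. At $\lambda=|l|\mu+\tau$, this expression tends to $\frac12C_1\rho\int\eta(r)e^{2i\tau r}dr$ if $|l|\in\{2,4,\dots,2^K\}$, and to zero otherwise.

For $l\in\mathbb Z$ let $f_l=\eta(r/2)e^{il\mu r}$. By \eqref{bessel}, $\lambda^{\frac{n-1}2}\widehat{f_l}(\lambda)$ decreases rapidly in $\lambda-|l|\mu$, uniformly in $\mu$. For $\pm l>0$, at $\lambda=|l|\mu+\tau$ it tends to
$$
|S^{n-1}|c_\mp\int r^{\frac{n-1}2}\eta(r/2)e^{\mp i\tau r}\,dr .
$$
By dominated convergence and Plancherel's theorem in $\tau$,
$$
\int G(|\xi|)\widehat{f_l}(\xi)\,d\xi\to
\begin{cases}C_2\rho,&l\in\{2,4,\dots,2^K\},\\0,&\text{all other }l\in\mathbb Z,\end{cases}
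$$
where $C_2$ is a nonzero absolute multiple of $\int r^{\frac{n-1}2}\eta^2\,dr$.

Now test \eqref{meas} on $\eta(r/2)P(\mu r)$, where $P$ is a trigonometric polynomial with $|P|\le1$. We get $\rho|\sum_{k=1}^K\widehat P(2^k)|\les N$. Taking the supremum over $P$ gives
$$
N\gtrsim\rho\Big\|\sum_{k=1}^Ke^{i2^kt}\Big\|_{L^1(0,2\pi)}\gtrsim\rho\sqrt K .
$$
The last step holds because the $L^2$ and $L^4$ norms of the sum are both $\approx\sqrt K$. This is false for large $K$.
\end{proof}

\section{Technical Lemmas}\label{sec:tech}

\begin{proof}[Proof of Lemma~\ref{lem:ident}]
Set $\Lambda=\infty$ if $\vp\in\mS$. Let $\widehat f\in C_c^\infty(\Omega_\Lambda\setminus\{0\})$ and $u=\Op(\vp)f$. The identity $(H_0-|\xi|^{2m})T_V\vp=V\vp$ holds in distributions for $V\in L_c^\infty$, and it passes to the limit. So \eqref{LS} gives $(H_0+V)u=\Op(\vp)H_0f$. By \eqref{op}, $u$ lies in every $L^p$. Hence $Vu\in L^{p_0}\subset H^{-m}$, and so $u\in H^m$. Thus $u$ lies in the domain of $H$ and $H\Op(\vp)f=\Op(\vp)H_0f$. It follows that $e^{-itH}\Op(\vp)f=\Op(\vp)e^{-itH_0}f$. Using \eqref{LS} again,
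\begin{equation}\label{cook}
\|e^{itH}e^{-itH_0}\zeta(D)f-\Op(\vp)f\|_2=\|\Op(T_V\vp)e^{-itH_0}f\|_2 .
\end{equation}

We show that the right side tends to zero as $t\to-\infty$. By \eqref{op} we may replace $V$ there by an approximant in $L_c^\infty$, keeping $\vp$ fixed. Writing the resolvent as a Laplace transform gives
\begin{equation}\label{time}
\Op(T_V\vp)f=i\int_0^\infty e^{-i\tau H_0}V\Op(\vp)e^{i\tau H_0}f\,d\tau .
\end{equation}
By stationary phase, $\|e^{i\tau H_0}f\|_\infty\les_f\la\tau\ra^{-n/2}$. Now \eqref{op} with $p=\infty$ bounds the right side of \eqref{cook} by a multiple of $\|V\|_2\int_0^\infty\la\tau-t\ra^{-n/2}d\tau$. This tends to zero because $n\geq3$.

Hence $W\zeta(D)f=\Op(\vp)f$. By density in $L^2$, the same holds for all Schwartz $f$ with $\supp\widehat f\subset\Omega_\Lambda$. If $\Lambda<\infty$, then $\zeta(D)=\zeta(D)\chi_0(4D/\Lambda)$. So in both cases \eqref{op} gives $\|W\zeta(D)f\|_p\les\|f\|_p$ for all Schwartz $f$. The extension to all of $L^\infty$ is by duality.
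\end{proof}

The following classical smoothing property of spherical means was used in Sections~\ref{sec:inv} and \ref{sec:counter}.

\begin{lemma}\label{lem:radial}
Let $\theta\in C_c^\infty(0,\infty)$, and let $\nu$ be a finite measure on $\R^n$. Suppose that for $\lambda\in\supp\theta$, $G(\lambda)$ is the mean of $\widehat\nu$ over $|\xi|=\lambda$. Then $\theta(\lambda)G(\lambda)=\int e^{i\lambda t}v(t)\,dt$, where
$$
\int\la t\ra^{\frac{n-1}2}|v(t)|\,dt\les_\theta\|\nu\| .
$$
\end{lemma}

\begin{proof}
We have $G(\lambda)=\int j(\lambda|y|)\,d\nu(y)$. So it suffices to treat $G(\lambda)=j(\lambda r)$, uniformly in $r\ge0$. By \eqref{bessel} and integration by parts,
$$
|v(t)|\les\la r\ra^{-\frac{n-1}2}\sum_\pm\la t\mp r\ra^{-n-1}.
$$
The claim follows from $\la t\ra\les\la r\ra\la t\mp r\ra$.
\end{proof}

\end{document}
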